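\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{mathrsfs}
\usepackage{geometry}
\def \k{\Bbbk}
\def \id{\operatorname{id}}
\def \gr{\operatorname{gr}}
\def \Ext{\operatorname{Ext}}
\def \Hom{\operatorname{Hom}}
\def \Sym{\operatorname{Sym}}
\def \one{\mathbf{1}}
\def \B{\mathcal{B}}
\def \YD{\mathcal{YD}}
\def \C{\mathscr{C}}
\def \E{\mathscr{E}}
\def \Z{\mathscr{Z}}
\def \O{\mathcal{O}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Quasi-quantum groups with a given Majid coradical]{Finite quasi-quantum groups with a given Majid coradical}
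\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove a Jordan type theorem for the generalized lifting method. Let $L$ be a finite-dimensional coquasi-Hopf algebra over an algebraically closed field of characteristic zero. We show that there is a constant $b(L)$ with the following property: every finite-dimensional coquasi-Hopf algebra $H$ whose coradical generates $L$ is gauge equivalent to the bosonization of an exterior algebra over a coquasi-Hopf subalgebra of $H$ of dimension at most $b(L)$. The dual Chevalley property is not assumed, and nothing is assumed about the infinitesimal braiding. Thus, once the first step of the method is fixed, the other two steps only have to be carried out in bounded dimension. In particular, if $\dim L$ is odd, then $\dim H$ is bounded in terms of $L$.
\end{abstract}
\maketitle

\section{Introduction}
The lifting method was introduced by Andruskiewitsch and Schneider \cite{AS02,AS10} to classify Hopf algebras whose coradical is a Hopf subalgebra. One fixes the coradical, determines the graded braided Hopf algebras that can occur over it, and then computes their deformations. Over abelian groups in characteristic zero, Angiono \cite{Ang13} proved that only Nichols algebras occur in the finite-dimensional case, and Angiono and Garc\'ia Iglesias \cite{AG19} proved that all liftings are cocycle deformations. The first of these results has very recently been announced for all finite groups \cite{ASC26}. For pointed coquasi-Hopf algebras over abelian groups, see \cite{HLYY26}.

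In general the coradical $H_0$ of a Hopf algebra $H$ is not a subalgebra. Andruskiewitsch and Cuadra \cite{AC13} therefore replaced it by the subalgebra $H_{[0]}$ that it generates, and replaced the coradical filtration by the standard filtration. Yu and Zhen \cite{YZ26} carried this over to coquasi-Hopf algebras, calling $H_{[0]}$ the Majid coradical. The classification of finite quasi-quantum groups, or equivalently of finite integral tensor categories \cite{EO04}, then falls into three steps \cite[Remark 3.5]{YZ26}. One has to find the possible Majid coradicals $L$, the connected graded Hopf algebras $R$ in ${}^L_L\YD$, and the liftings of $R\#L$. The first step has been studied recently by Xiong and Hu \cite{XH26}. Results on the other two are available for special $L$, notably for basic Hopf algebras \cite{AA20}; see the survey \cite{Ang26}. They rest on an explicit knowledge of the Nichols algebras involved.

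For a general $L$ no such knowledge is available, and it is natural to ask whether the last two steps form a finite problem at all. There is one obvious source of unbounded examples, namely exterior algebras, which already appear over $\k\mathbb{Z}_2$ (see \cite{AEG01}). On the other hand, Gra\~na \cite{Gra00} showed that a finite group of odd order carries only finitely many finite-dimensional Nichols algebras. Are exterior algebras the only source of unboundedness? If so, can they be split off from $H$ itself, and not just from a graded degeneration of $H$?

In this paper, we answer both questions affirmatively for every $L$. We construct a constant $b(L)$ such that every finite-dimensional coquasi-Hopf algebra $H$ with $H_{[0]}=L$ has a coquasi-Hopf subalgebra $K$ satisfying
\begin{equation}\label{eq:intro}
L\subseteq K,\qquad \dim K\leq b(L),\qquad H\sim \Lambda(W)\#K.
\end{equation}
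Here $\Lambda(W)$ is an exterior algebra in ${}^K_K\YD$, and $\sim$ denotes gauge equivalence (see Theorem \ref{thm:main}). This resembles Jordan's theorem on finite linear groups, with exterior algebras in the role of abelian normal subgroups. When $H$ is a Hopf algebra, it follows that $H$ is a cocycle deformation of $\Lambda(W)\#K$; to our knowledge this case is also new. As applications, $H$ is generated by $H_1$ together with a subalgebra of bounded dimension, and $\dim H$ is bounded whenever $\dim L$ is odd (see Corollaries \ref{coro:generation} and \ref{coro:odd}). The latter extends Gra\~na's bound from group algebras to all coquasi-Hopf algebras of odd dimension.

The proof uses no classification of Nichols algebras. We first degenerate $H$ to $\B(U)\#L$ with $U$ semisimple; degenerations to Nichols algebras go back to \cite{AS02} and were studied systematically by Meir \cite{Mei22}. A simple summand of $U$ of multiplicity at least five turns out to be a fermion that centralizes $U$ (see Corollary \ref{coro:multiplicity}). For this we use the reflections of \cite{AHS10,HS10}, in the categorical form of \cite{BLS15}; see also \cite{Li26}. The main difficulty is to return from the degeneration to $H$. We do this in the Drinfeld center, where the fermions give extensions of the unit object, equipped with a bilinear form. For parity reasons, the space of obstructions to lifting these extensions stays bounded however many fermions there are (see Lemma \ref{lem:special} and Proposition \ref{prop:lifting}). Finally, we show that a suitable nondegenerate pair of such extensions splits an exterior algebra off $H$ (see Proposition \ref{prop:splitting}). This last step is inspired by the decoupling of free fermions in conformal field theory \cite{GS88} and by M\"uger's factorization theorem \cite{Mug03}.

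The strongest conceivable statement would be that $H$ is always gauge equivalent to the bosonization of a Nichols algebra over $L$. We do not prove this. Our theorem reduces the last two steps to bounded dimension, but it does not solve them there.

The paper is arranged as follows. Section \ref{section2} collects the necessary facts on bosonizations and fermionic objects, and treats Nichols algebras with large multiplicities. In Section \ref{section3}, we follow fermionic objects through degenerations. Section \ref{section4} contains the splitting criterion, the main theorem and its consequences.

\section{On fermionic objects and Nichols algebras}\label{section2}
Throughout, $\k$ is an algebraically closed field of characteristic zero, and coquasi-Hopf algebras and their comodules are finite-dimensional. Our general references are \cite{BCPV19} and \cite{EGNO15}. Associativity constraints are suppressed, and tensor subcategories are closed under subquotients.

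\subsection{Coquasi-Hopf algebras and bosonizations}
For a coquasi-Hopf algebra $H$, let $\C_H$ be the finite tensor category of left $H$-comodules, and let $\Z_H\simeq{}^H_H\YD$ be its Drinfeld center. In both categories $\dim X$ denotes the dimension of the underlying vector space, which is the Frobenius-Perron dimension. The half-braiding of $M\in\Z_H$ is written $\sigma_{M,X}:M\otimes X\to X\otimes M$, and the braiding of $\Z_H$ is $c_{X,M}=\sigma_{M,X}^{-1}$. We abbreviate $c_{Y,X}c_{X,Y}$ to $c^2$, and say that $X$ \textit{centralizes} $Y$ if this morphism is the identity.

The category $\Z_H$ is the module category of a quasitriangular quasi-Hopf algebra $D_H$, the Drinfeld double. Its underlying space is $H\otimes H^*$, and its structure maps are given by explicit formulas in those of $H$ \cite{HN99}. Two coquasi-Hopf algebras are \textit{gauge equivalent}, that is, isomorphic after a twist, if and only if their comodule categories are tensor equivalent \cite{NS08}. Two Hopf algebras with this property are cocycle deformations of each other \cite{Sch96}.

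The \textit{Majid coradical} $H_{[0]}$ is the coquasi-Hopf subalgebra generated by the coradical of $H$, and the \textit{standard filtration} is given by $H_{[n+1]}=H_{[0]}\wedge H_{[n]}$. For a Hopf algebra $R$ in $\Z_L$, we write $R\#L$ for its bosonization \cite{AP13,BN02}.

\begin{lemma}\emph{(}\cite[Lemma 3.3 and Corollary 3.4]{YZ26}\emph{)}\label{lem:YZ}
Let $H$ be a coquasi-Hopf algebra and $L=H_{[0]}$. The standard filtration is a coquasi-Hopf algebra filtration, and $\gr H\cong R\#L$ for a connected graded Hopf algebra $R$ in $\Z_L$.
\end{lemma}
We call $V=R(1)$ the \textit{infinitesimal braiding} of $H$.

We shall use two standard descriptions of a finite-dimensional bosonization. First, $\C_{R\#L}$ is the category of left $R$-comodules in $\C_L$, where the coaction on a tensor product is defined by means of the half-braiding of $R$. Second, there is a braided equivalence
\begin{equation}\label{eq:center}
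\Z_{R\#L}\simeq{}^R_R\YD(\Z_L).
\end{equation}
For Hopf algebras this is due to Bespalov \cite{Bes97}. In general, the usual formula for the braiding of Yetter-Drinfeld modules defines a braided functor from the right-hand side to the left. It is fully faithful, because the whole structure can be read off from the half-braidings with the objects of $\C_L$ and with $R$. Both sides have Frobenius-Perron dimension $(\dim R\dim L)^2$ by \cite[Section 6]{Shi19}, so the functor is an equivalence. Note that an object of $\Z_L$ which centralizes $R$ becomes an object of $\Z_{R\#L}$ when it is given the trivial action and coaction.

\subsection{Fermionic objects}\label{subsection:fermion}
In this subsection, let $\Z=\Z_H$ and let $\E\subseteq\Z$ be a symmetric fusion subcategory. By Deligne's theorem \cite{Del02}, $\E\simeq\operatorname{Rep}(G,z)$ for a finite group $G$ and a central element $z$ with $z^2=1$. An object of $\E$ is \textit{even} or \textit{odd} according as $z$ acts on it by $1$ or by $-1$. We denote by $d_X$ the categorical dimension of $X\in\E$ for the symmetric structure, so that $\sum_S d_S^2=|G|$, where $S$ runs over the simple objects.

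\begin{definition}
An object $W$ of $\Z$ is called fermionic if it is an odd object of some symmetric fusion subcategory. In this case its Nichols algebra $\B(W)=\Sym(W)$ is denoted by $\Lambda(W)$ and is called an exterior algebra.
\end{definition}
As a representation of $G$, the algebra $\Lambda(W)$ is the usual exterior algebra. In particular, $\dim\Lambda(W)=2^{\dim W}$.

Let $\E'$ be the full subcategory of objects of $\Z$ that centralize every object of $\E$.
\begin{lemma}\label{lem:parity}
With the above notation, we have
\begin{itemize}
\item[(1)] $\E'$ is a direct summand of the abelian category $\Z$;
\item[(2)] $\Ext^1_{\Z}(X,X')=0$ whenever $X,X'\in\E$ have the same parity.
\end{itemize}
\end{lemma}
\begin{proof}
(1) For $X\in\Z$, put $e_X=|G|^{-1}\sum_S d_S\operatorname{ptr}_S(c_{S,X}c_{X,S})$, where $\operatorname{ptr}_S$ is the partial trace over the simple object $S$ of $\E$. This is a natural endomorphism of the identity functor, and $e_X=\id$ for $X\in\E'$. By the sliding property of the loop colored by $\sum_S d_SS$, the image of $e_X$ centralizes $\E$. Hence $e$ is an idempotent, and $\E'$ is the direct summand on which $e=\id$.

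(2) The object $X'\otimes X^*$ is even. It is therefore a summand of a multiple of the algebra $\Gamma\in\E$ of functions on $G/\langle z\rangle$. The category $\Z_\Gamma$ of $\Gamma$-modules is a de-equivariantization of $\Z$, and hence is a finite tensor category with unit $\Gamma$. By adjunction, $\Ext^1_{\Z}(\one,\Gamma)=\Ext^1_{\Z_\Gamma}(\Gamma,\Gamma)$. This vanishes, since in characteristic zero the unit of a finite tensor category has no self-extensions \cite[Theorem 4.4.1]{EGNO15}.
\end{proof}

Letting $S$ run over the odd simple objects of $\E$, we set
$$
T=\bigoplus_S \Ext^1_{\Z}(S,\one)\otimes S,\qquad h^i(\E)=\sum_S\dim S\cdot\dim\Ext^i_{\Z}(S,\one).
$$
Thus $\dim T=h^1(\E)$. There is a universal extension
\begin{equation}\label{eq:universal}
0\to\one\to Y\to T\to0,
\end{equation}
from which every extension of an odd object of $\E$ by $\one$ is obtained by pullback. For a subobject $N\subseteq T$, we write $Y_N$ for its preimage in $Y$.

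By Lemma \ref{lem:parity}(1), $Y$ lies in $\E'$. The endomorphism $c^2-\id$ of $Y\otimes Y$ therefore has zero composite with the projections onto $T\otimes Y$ and $Y\otimes T$. It also vanishes on $\one\otimes Y+Y\otimes\one$. Hence it is induced by a morphism
$$
\omega:T\otimes T\to\one,
$$
and $\omega c_{T,T}=\omega$. In terms of $G$, this is an invariant alternating form on the representation $T$. We denote the dimension of its radical by $s(\E)$.

\subsection{Nichols algebras with large multiplicities}
In this subsection we work with $\mathbb{Z}^2$-graded objects of $\Z=\Z_L$, the grading having no effect on the braiding. We need the following result of \cite{BLS15}. Let $A$ be a Hopf algebra with invertible antipode in a braided category, and suppose that it has a dual Hopf algebra $A^*$. Then there is a braided equivalence
\begin{equation}\label{eq:Omega}
\Omega:{}^A_A\YD\to{}^{A^*}_{A^*}\YD.
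\end{equation}
It is the identity on underlying objects. The $A^*$-action is obtained by dualizing the $A$-coaction, and the $A^*$-coaction by dualizing the $A$-action. If $A=\B(P)$ is finite-dimensional, then $A^*\cong\B(P^*)$.

\begin{lemma}\label{lem:simpleYD}
Let $A=\B(P)$ be finite-dimensional, with $P$ homogeneous of nonzero degree, and let $M$ be a simple graded Yetter-Drinfeld module over $A$. Then the coinvariants of $M$ form a single homogeneous component $N$, which is simple in $\Z$. Moreover, $M=N$ if and only if $P$ centralizes $N$.
\end{lemma}
\begin{proof}
Since $A$ is connected, the coinvariants are nonzero. Let $N$ be any nonzero homogeneous subobject of them. Then $A\cdot N$ is a Yetter-Drinfeld submodule, so $A\cdot N=M$. It follows that $N$ is the whole extreme homogeneous component of $M$, which proves the first assertion.

By the Yetter-Drinfeld condition, the composite $P\otimes N\to M\to P\otimes N$ of the action and the relevant component of the coaction is $\id-c^2$. If $M=N$, this composite is zero. Conversely, if it is zero, then $P\cdot N$ consists of coinvariants. Hence $P\cdot N=0$ and $M=N$.
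\end{proof}

\begin{proposition}\label{prop:four}
Let $S,X\in\Z$ be simple objects, possibly isomorphic. If $\B(S^{\oplus4}\oplus X)$ is finite-dimensional, then $S$ centralizes $X$.
\end{proposition}
\begin{proof}
We first describe one reflection. Let $Q$ be simple and not centralized by $P$, and suppose that $R=\B(P\oplus Q^{\oplus j})$ is finite-dimensional for some $j\geq1$. Put $P$ in degree $(1,0)$ and $Q^{\oplus j}$ in degree $(0,1)$. The projection onto $A=\B(P)$ gives $R=J\#A$, where $J$ is a graded Hopf algebra in ${}^A_A\YD(\Z)$. The part of $J$ of second degree zero is $\one$. The part of second degree one is $M^{\oplus j}$, where
$$
M=(\operatorname{ad}A)(Q)=M_0\oplus\cdots\oplus M_m,\qquad M_0=Q,\quad M_m\neq0,
$$
and $M_i$ has degree $(i,1)$.

The coinvariants of $M$ are primitive in the Nichols algebra $R$, so they equal $Q$. Every nonzero Yetter-Drinfeld submodule of $M$ therefore contains $Q$, and $M$ is simple. Lemma \ref{lem:simpleYD} gives $m\geq1$. Since $A$ acts trivially on $M_m$, this component is coinvariant in $\Omega(M)$. Applying Lemma \ref{lem:simpleYD} to $\Omega(M)$, we see that $M_m$ is simple and is not centralized by $P^*$.

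Consider the graded Hopf algebra $R'=\Omega(J)\#A^*$ in $\Z$, and regrade it by $(x,y)\mapsto(my-x,y)$. Then $P^*$ and $M_m^{\oplus j}$ are primitive subobjects of degrees $(1,0)$ and $(0,1)$. The subalgebra that they generate maps onto $\B(P^*\oplus M_m^{\oplus j})$. Hence
\begin{equation}\label{eq:reflectiondim}
\dim\B(P^*\oplus M_m^{\oplus j})\leq\dim R'=\dim R,
\end{equation}
and in the case of equality this Nichols algebra is isomorphic to $R'$ as a graded object.

Define the \textit{mean degree} of $R$ to be $(p,q)=(\dim R)^{-1}\sum_{x,y}\dim R_{(x,y)}\cdot(x,y)$. Mean degrees add under tensor products, and that of $A$ is $(n,0)$ with $n>0$. So the mean degree of $R'$, after regrading, is
\begin{equation}\label{eq:mean}
(mq-p+2n,\,q).
\end{equation}

Now suppose that the proposition fails. There are finitely many counterexamples $(S,X)$ up to isomorphism. For each of them, let $a$ and $b$ be the mean degrees of $\B(S^{\oplus4}\oplus X)$ with respect to $S^{\oplus 4}$ and $X$. Among the counterexamples whose Nichols algebra has minimal dimension, choose one with $a+2b$ maximal.

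Reflect with $P=S^{\oplus4}$, $Q=X$ and $j=1$. The four copies of $S$ refine the first degree to a $\mathbb{Z}^4$-grading. The simple object $M_m$ is concentrated in one multidegree, which is invariant under permutations of the four copies. Hence $4$ divides $m$, and $m\geq4$. The pair $(S^*,M_m)$ is again a counterexample, so equality holds in \eqref{eq:reflectiondim}. By \eqref{eq:mean} and the maximality of $a+2b$, we get $a\geq mb-a+2n>4b-a$. Thus $a>2b$.

Reflect instead with $P=X$, $Q=S$ and $j=4$. This time $(M_m,X^*)$ is a counterexample, and the same argument gives $b\geq ma-b+2n>a-b$. Thus $2b>a$, a contradiction.
\end{proof}

The number four cannot be lowered, as the Nichols algebra of Cartan type $D_4$ at $q=-1$ shows.

Let $\mathcal{U}(L)$ be the set of isomorphism classes of semisimple objects $U_0\in\Z_L$ such that $\B(U_0)$ is finite-dimensional and every simple object occurs in $U_0$ at most four times. This set is finite and contains $0$.

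\begin{corollary}\label{coro:multiplicity}
Let $U\in\Z_L$ be semisimple with $\B(U)$ finite-dimensional. Then $U=U_0\oplus U_1$, where $U_0\in\mathcal{U}(L)$ and $U_1$ is a fermionic object that centralizes $U$. Moreover, $\B(U)\cong\Lambda(U_1)\otimes\B(U_0)$.
\end{corollary}
\begin{proof}
Let $U_1$ be the sum of the isotypic components of multiplicity at least five, and $U_0$ the sum of the others. By Proposition \ref{prop:four}, $U_1$ centralizes $U$. In particular, it generates a symmetric tensor subcategory $\E$. A finite symmetric tensor category is the representation category of a finite supergroup \cite{Del02}, so tensor products of its simple objects are semisimple. Hence $\E$ is a fusion category. A nonzero even object has an infinite-dimensional symmetric algebra, so $U_1$ is odd.

Since $U_1$ centralizes $U_0$, the tensor product $\Lambda(U_1)\otimes\B(U_0)$ is a graded Hopf algebra. It is generated by $U$ and has no other primitives, so it is $\B(U)$.
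\end{proof}

\section{Degenerations of coquasi-Hopf algebras}\label{section3}
In this section, we fix a coquasi-Hopf algebra $L$. We call $H$ a coquasi-Hopf algebra \textit{over} $L$ if $L$ is a coquasi-Hopf subalgebra of $H$ containing $H_0$.

\subsection{From the standard filtration to Nichols algebras}
\begin{definition}
Let $H$ and $H'$ be coquasi-Hopf algebras over $L$. We say that $H'$ is a degeneration of $H$ if $H'\cong\gr_FH$, compatibly with the inclusions of $L$, for a finite increasing filtration $\{F_nH\}_{n\in\mathbb{Z}}$ such that
\begin{itemize}
\item[(1)] all structure maps of $H$, for some choice of coquasi-antipode, are filtered, where $\k$ is placed in degree zero;
\item[(2)] $L\subseteq F_0H$ and $L\cap F_{-1}H=0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:chain}
Let $H$ have Majid coradical $L$ and infinitesimal braiding $V$. Then there is a semisimple object $U\in\Z_L$ with $\dim U\geq\dim V$ such that $\B(U)\#L$ is obtained from $H$ by finitely many degenerations.
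\end{lemma}
\begin{proof}
By Lemma \ref{lem:YZ}, $H$ degenerates to $R\#L$ with $R(1)=V$. The structure maps of a bosonization are given by formulas in those of its two factors. A finite Hopf algebra filtration of $R$ in $\Z_L$ therefore gives a degeneration of $R\#L$ to $(\gr R)\#L$.

Starting from a connected graded $R$, we proceed as follows. First filter by the powers of the augmentation ideal $R^+$. The resulting graded Hopf algebra is generated by its component $Q=R^+/(R^+)^2$ of degree one, and $\dim Q\geq\dim R(1)$. Next choose a composition series of $Q$, and extend it multiplicatively to a filtration of this algebra. It is a Hopf algebra filtration because $Q$ is primitive. We obtain a graded Hopf algebra generated by a semisimple component of degree one, of dimension $\dim Q$.

If this is a Nichols algebra, we stop. Otherwise its primitive part is strictly larger than its component of degree one. We then pass to the graded Hopf algebra associated with the coradical filtration, and begin again. The component of degree one grows in each round, while the total dimension is fixed. So the process terminates.
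\end{proof}

Let $H$ be a coquasi-Hopf algebra over $L$ and $\E\subseteq\Z_H$ a fusion subcategory. The image of a fusion category under a tensor functor is semisimple, by \cite[Theorem 2.5]{EO04}. The objects of $\E$ are therefore semisimple $H$-comodules, and so are $L$-comodules. Restricting their half-braidings to $\C_L$, we obtain a braided functor $\rho:\E\to\Z_L$.

\begin{definition}
A symmetric fusion subcategory $\E\subseteq\Z_H$ is called admissible if $\rho$ sends its simple objects to pairwise nonisomorphic simple objects.
\end{definition}

For $i=1,2$, we define
\begin{equation}\label{eq:ci}
e_i(L)=\max_{U_0\in\mathcal{U}(L)}\ \sum_S\dim S\cdot\dim\Ext^i_{\Z_{\B(U_0)\#L}}(S,\one),
\end{equation}
where $S$ runs over the simple objects of $\Z_{\B(U_0)\#L}$. The point of the next lemma is that its last two bounds do not depend on $U_1$.

\begin{lemma}\label{lem:special}
Let $U=U_0\oplus U_1$ be as in Corollary \ref{coro:multiplicity}. Then $\Z_{\B(U)\#L}$ has an admissible subcategory $\E$ such that
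$$
h^1(\E)\geq2\dim U_1,\qquad h^2(\E)\leq e_2(L),\qquad s(\E)\leq e_1(L).
$$
\end{lemma}
\begin{proof}
Write $L'=\B(U_0)\#L$ and $\Z=\Z_{\B(U)\#L}$, and let $\E\subseteq\Z_L$ be generated by $U_1$. Since $\E$ centralizes $U$, trivial actions and coactions embed it into $\Z_{L'}$ and into $\Z$. It is clearly admissible. By Corollary \ref{coro:multiplicity}, $\C_{\B(U)\#L}$ is the category of $\Lambda(U_1)$-comodules in $\C_{L'}$. Hence \eqref{eq:center} identifies $\Z$ with the category of Yetter-Drinfeld modules over $\Lambda(U_1)$ in $\Z_{L'}$.

Such a module centralizes $\E$ if and only if its underlying object does. As $\Lambda(U_1)$ is commutative and cocommutative, the Yetter-Drinfeld condition then just says that the action and the coaction commute. Put $E=U_1\oplus U_1^*$. We conclude that the centralizer of $\E$ in $\Z$ is the category of $\Lambda(E)$-modules in the centralizer of $\E$ in $\Z_{L'}$. By Lemma \ref{lem:parity}(1), Ext groups may be computed inside these centralizers. In particular, for $X\in\E$ adjunction gives
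$$
\Ext^i_{\Z}(\Lambda(E)\otimes X,\one)=\Ext^i_{\Z_{L'}}(X,\one).
$$

Let $S\in\E$ be odd and simple. The Koszul complex resolves $S$ by the modules $\Lambda(E)\otimes E_j\otimes S$, where $E_j\subseteq E^{\otimes j}$, $E_0=\one$ and $E_1=E$. Therefore
\begin{equation}\label{eq:Koszul}
\dim\Ext^n_{\Z}(S,\one)\leq\sum_{i+j=n}\dim\Ext^i_{\Z_{L'}}(E_j\otimes S,\one).
\end{equation}
Take $n=2$. The term with $j=2$ vanishes because $E_2\otimes S$ is odd. The term with $j=1$ vanishes by Lemma \ref{lem:parity}(2), because $E\otimes S$ is even. This proves $h^2(\E)\leq e_2(L)$. Taking $n=1$ in \eqref{eq:Koszul}, we get $h^1(\E)\leq\dim E+e_1(L)$.

Finally, consider the $\Lambda(E)$-module $\one\oplus E^*$ on which $E$ acts by the evaluation $E\otimes E^*\to\one$. It is an extension of $E^*\cong U_1\oplus U_1^*$ by $\one$. Viewed as a Yetter-Drinfeld module, it has nontrivial coaction only on $U_1$, given by $\id:U_1\to U_1\otimes\one$. It has nontrivial action only on $U_1^*$, given by the evaluation. So its braiding with itself differs from that of $\Z_{L'}$ exactly by the evaluation $U_1\otimes U_1^*\to\one$. It follows that the pullback of $\omega$ along the classifying map $E^*\to T$ is the hyperbolic form, which is nondegenerate. Hence $E^*$ embeds into $T$ and meets the radical trivially. We obtain $h^1(\E)\geq\dim E=2\dim U_1$ and $s(\E)\leq h^1(\E)-\dim E\leq e_1(L)$.
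\end{proof}

\subsection{The lifting of fermionic objects}
We now pass from a degeneration back to the original coquasi-Hopf algebra.

\begin{proposition}\label{prop:lifting}
Let $H'$ be a degeneration of $H$, and let $\E\subseteq\Z_{H'}$ be admissible. Then there is an admissible subcategory $\tilde\E\subseteq\Z_H$ such that
$$
h^1(\tilde\E)-h^2(\tilde\E)\geq h^1(\E)-h^2(\E),\qquad s(\tilde\E)+h^2(\tilde\E)\leq s(\E)+h^2(\E).
$$
\end{proposition}
\begin{proof}
Let $\O=\k[[t]]$ and $\mathbb{F}=\k((t))$. The Rees lattice $\mathbb{H}=\sum_nt^n\O\otimes F_nH$ in $\mathbb{F}\otimes H$ is stable under all structure maps, and $\mathbb{H}/t\mathbb{H}=H'$. Consequently $\mathbb{D}=\mathbb{H}\otimes_\O\Hom_\O(\mathbb{H},\O)$ is a quasitriangular quasi-Hopf algebra over $\O$, with generic fiber $\mathbb{F}\otimes D_H$ and special fiber $D_{H'}$. Put $\O_n=\O/t^n\O$. A \textit{lift} of $X\in\Z_{H'}$ over $\O_n$ or $\O$ is a $\mathbb{D}$-module that is free over this ring and reduces to $X$ modulo $t$.

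We first show that the objects of $\E$ lift over $\O$. If $X,X'\in\E$ have the same parity, then $\Ext^1(X,X')=0$ by Lemma \ref{lem:parity}(2). Every morphism $X\to X'$ therefore extends to any given lifts. In particular, a lift of an even or odd object is unique up to isomorphism.

Suppose that the objects $X$ of $\E$ have lifts $X_n$ over $\O_n$, chosen as direct sums of lifts of simple objects. Let $o(X)\in\Ext^2(X,X)$ be the obstruction to lifting $X_n$ over $\O_{n+1}$. By the preceding paragraph, $o$ is natural on $\E$. Moreover,
\begin{equation}\label{eq:derivation}
o(X\otimes X')=o(X)\otimes\id+\id\otimes o(X').
\end{equation}
Indeed, $o(X)$ is the class that links the two lowest homology objects of the complex $X_n\otimes^{\mathbf{L}}_{\O_{n+1}}\k$, both of which are $X$. The natural map
$$
(X_n\otimes^{\mathbf{L}}_{\O_{n+1}}\k)\otimes(X'_n\otimes^{\mathbf{L}}_{\O_{n+1}}\k)\to(X_n\otimes_{\O_n}X'_n)\otimes^{\mathbf{L}}_{\O_{n+1}}\k
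$$
is the identity on $\mathrm{H}_0$ and the sum map on $\mathrm{H}_1$, which gives \eqref{eq:derivation}.

We now average, as in the proof of Ocneanu rigidity \cite{ENO05}. Let $S$ run over the simple objects of $\E$, and put $\tau=\sum_Sd_S\operatorname{tr}(o(S))\in\Ext^2(\one,\one)$. Since $o$ is natural, the sliding property gives
$$
\sum_Sd_S\operatorname{ptr}_S\bigl(o(X\otimes S)\bigr)=\tau\otimes\id_X.
$$
By \eqref{eq:derivation}, the left-hand side equals $\bigl(\sum_Sd_S^2\bigr)o(X)+\id_X\otimes\tau$. In a braided category $\tau\otimes\id_X=\id_X\otimes\tau$, so $o(X)=0$. By induction and passage to the limit, every simple $S\in\E$ has a lift $\mathbb{S}$ over $\O$.

The modules $\mathbb{F}\otimes_\O\mathbb{S}$ are absolutely simple and pairwise nonisomorphic. As $\k$ is algebraically closed, they are of the form $\mathbb{F}\otimes\tilde S$ for simple objects $\tilde S\in\Z_H$. By the uniqueness of lifts, the direct sums of the $\tilde S$ form a fusion subcategory $\tilde\E$. The lattices $\mathbb{S}$ define a formal deformation of the braided fusion category $\E$, and such a deformation is trivial by Ocneanu rigidity \cite{ENO05}. Hence $\tilde\E$ is symmetric, and $\tilde S$ has the same parity as $S$.

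Next we check that $\tilde\E$ is admissible. We know that $\tilde S$ is an $L$-comodule, and $\mathbb{H}\cap(\mathbb{F}\otimes L)=\O\otimes L$. So $\mathbb{S}$ restricts to a lattice over $\O\otimes D_L$, with generic fiber $\mathbb{F}\otimes\rho(\tilde S)$ and special fiber $\rho(S)$. The $D_L$-modules $\rho(\tilde S)$ and $\rho(S)$ thus have the same character. Since the latter is simple, they are isomorphic.

It remains to compare the invariants. For an odd simple $S$, let $\mathbb{E}^i_S=\Ext^i_{\mathbb{D}}(\mathbb{S},\O)$. This is a finitely generated $\O$-module of rank $\dim\Ext^i(\tilde S,\one)$. Since $\Hom(S,\one)=0$, there is an exact sequence
$$
0\to\mathbb{E}^1_S\xrightarrow{t}\mathbb{E}^1_S\to\Ext^1(S,\one)\to\mathbb{E}^2_S\xrightarrow{t}\mathbb{E}^2_S\to\Ext^2(S,\one).
$$
In particular, $\mathbb{E}^1_S$ is free. Put $\delta=\sum_S\dim S\cdot\dim\ker(t|_{\mathbb{E}^2_S})$, summing over the odd simple objects. The sequence yields
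\begin{equation}\label{eq:delta}
h^1(\tilde\E)=h^1(\E)-\delta,\qquad h^2(\tilde\E)\leq h^2(\E)-\delta.
\end{equation}

Form the universal extension of $\mathbb{T}=\bigoplus_S\mathbb{E}^1_S\otimes_\O\mathbb{S}$ by $\O$. On its tensor square, $c^2-\id$ is induced by a form $\mathbb{T}\otimes_\O\mathbb{T}\to\O$, because this is so over $\mathbb{F}$. The generic fiber of this form is the form $\omega$ of $\tilde\E$, with scalars extended. Its special fiber is the restriction of the form $\omega$ of $\E$ to the subobject $\mathbb{T}/t\mathbb{T}\subseteq T$, which has codimension $\delta$. The radical of this restriction has dimension at most $s(\E)+\delta$, and the radical of the generic fiber is no larger. Thus $s(\tilde\E)\leq s(\E)+\delta$. Together with \eqref{eq:delta}, this completes the proof.
\end{proof}

\begin{corollary}\label{coro:manyfermions}
Let $H$ have Majid coradical $L$ and infinitesimal braiding $V$. Then there exist $U_0\in\mathcal{U}(L)$, an integer $w\geq0$ and an admissible subcategory $\E\subseteq\Z_H$ such that
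\begin{eqnarray*}
&\dim H=2^w\dim\B(U_0)\dim L,\qquad \dim V\leq w+\dim U_0,&\\
&h^1(\E)\geq2w-e_2(L),\qquad s(\E)\leq e_1(L)+e_2(L).&
\end{eqnarray*}
\end{corollary}
\begin{proof}
Take $U$ from Lemma \ref{lem:chain}, decompose it by Corollary \ref{coro:multiplicity}, and put $w=\dim U_1$. This gives the first line. Start with the subcategory of Lemma \ref{lem:special}, and apply Proposition \ref{prop:lifting} to each degeneration in turn. The inequalities $h^1-h^2\geq2w-e_2(L)$ and $s+h^2\leq e_1(L)+e_2(L)$ hold at the start and are preserved at each step. They imply the second line.
\end{proof}

\section{Coquasi-Hopf algebras with a given Majid coradical}\label{section4}
\subsection{Splitting off an exterior algebra}
In this subsection, $H$ is a coquasi-Hopf algebra with Majid coradical $L$ and infinitesimal braiding $V$, and $\E\subseteq\Z_H$ is admissible. We keep the notation $T$, $Y$ and $\omega$ of Subsection \ref{subsection:fermion}. A subobject $N\subseteq T$ is called \textit{$L$-split} if $Y_N$ is an $L$-comodule and the sequence $0\to\one\to Y_N\to N\to0$ splits in $\Z_L$.

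\begin{lemma}\label{lem:Witt}
There are subobjects $N,N'\subseteq T$ such that $N$ is $L$-split, $\omega$ vanishes on $N'\otimes N'$, the pairing $\omega:N\otimes N'\to\one$ is nondegenerate, and
$$
\dim N\geq h^1(\E)-\dim V-e_1(L)-s(\E).
$$
\end{lemma}
\begin{proof}
Both ends of \eqref{eq:universal} are $L$-comodules, so the coaction maps $Y$ into $L\otimes Y+H_{[1]}\otimes\one$. Hence $\gr Y=\one\oplus T$ is a graded comodule over $\gr H=R\#L$, that is, a graded $R$-comodule in $\C_L$. Its coaction amounts to a morphism $\kappa:T\to V$ in $\C_L$.

For $X\in\C_L$, the isomorphism $\sigma_{Y,X}$ respects the two-step filtrations. So it induces an $R$-colinear map $\id\oplus\sigma_{T,X}:\gr Y\otimes X\to X\otimes\gr Y$. Colinearity says that
$$
(\id\otimes\kappa)\sigma_{T,X}=\sigma_{V,X}(\kappa\otimes\id).
$$
Thus $\kappa$ is a morphism in $\Z_L$. By admissibility, $T_1=\ker\kappa$ is a subobject of $T$ in $\E$. Its codimension is at most $\dim V$, and $Y_{T_1}$ is an $L$-comodule.

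For each simple $S\in\E$, pulling back $Y_{T_1}$ gives a linear map $\Hom(S,T_1)\to\Ext^1_{\Z_L}(\rho(S),\one)$. The kernels of these maps define an $L$-split subobject $T_0\subseteq T_1$. Its codimension in $T_1$ is at most $e_1(L)$, as we see by taking $U_0=0$ in \eqref{eq:ci}. The braiding of $Y_{T_0}$ with itself can be computed in $\Z_L$, where $Y_{T_0}\cong\one\oplus\rho(T_0)$. Hence $\omega$ vanishes on $T_0\otimes T_0$.

Let $N$ be a complement in $T_0$ to the intersection of $T_0$ with the radical of $\omega$. Then $N$ is $L$-split and satisfies the stated inequality. The form $\omega$ induces an epimorphism $T\to N^*$; choose a section $\iota$. Since $N$ is isotropic and $2$ is invertible, we can correct $\iota$ by a morphism $N^*\to N$ so that its image $N'$ is isotropic.
\end{proof}

\begin{proposition}\label{prop:splitting}
Let $N,N'\subseteq T$ be such that $N$ is $L$-split, $\omega$ vanishes on $N'\otimes N'$, and $\omega:N\otimes N'\to\one$ is nondegenerate. Then there are a coquasi-Hopf subalgebra $K$ with $L\subseteq K\subseteq H$ and a fermionic object $W\in\Z_K$ with $\dim W=\dim N$ such that $H$ is gauge equivalent to $\Lambda(W)\#K$. The corresponding tensor equivalence can be chosen to be the identity on $\C_K$.
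\end{proposition}
\begin{proof}
We use $N$ to construct $K$, and $N'$ to construct a retraction of $\C_H$ onto $\C_K$.

Fix a splitting $Y_N=\one\oplus N$ in $\Z_L$. It is in particular a splitting in $\C_H$. For $X\in\C_H$, the half-braiding $\sigma_{Y_N,X}$ is triangular with respect to it, with diagonal entries $\id_X$ and $\sigma_{N,X}$. Its remaining entry is a natural morphism $\partial_X:N\otimes X\to X$, which vanishes for $X\in\C_L$. The multiplicativity of the half-braiding gives
\begin{equation}\label{eq:Leibniz}
\partial_{X\otimes X'}=\partial_X\otimes\id+(\id\otimes\partial_{X'})(\sigma_{N,X}\otimes\id).
\end{equation}
The objects $X$ with $\partial_X=0$ are closed under direct sums, subquotients and tensor products. Applying naturality and \eqref{eq:Leibniz} to the evaluation, we see that they are also closed under duals. So they form the category $\C_K$ for a coquasi-Hopf subalgebra $K$ containing $L$.

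We have $\partial_N=0$, since $N\in\C_L$. Naturality of $\partial$ with respect to the morphism $\partial_X$ therefore gives
$$
\partial_X(\id\otimes\partial_X)=\partial_X\partial_{N\otimes X}=\partial_X(\id\otimes\partial_X)(\sigma_{N,N}\otimes\id).
$$
Hence $\partial_X$ extends to an action of $\Lambda(N)=\Sym(N)$ on $X$. Let $X^{(j)}$ be the kernel of the morphism $X\to\Lambda^{j+1}(N)^*\otimes X$ adjoint to the action. Then $X^{(0)}$ is the largest subobject of $X$ lying in $\C_K$, and $X^{(j)}/X^{(j-1)}$ embeds into $\Lambda^j(N)^*\otimes X^{(0)}$. Writing $r=\dim N=\dim N'$, we obtain
\begin{equation}\label{eq:socle}
\dim X\leq2^r\dim X^{(0)}\qquad\text{for all }X\in\C_H.
\end{equation}

Since $\omega$ vanishes on $N'\otimes N'$, the object $Y_{N'}$ generates a symmetric subcategory of $\Z_H$. Let $A$ be the quotient of $\Sym(Y_{N'})$ in which $\one\subseteq Y_{N'}$ is identified with the unit. It is a commutative algebra in $\Z_H$. It is filtered by the subobjects $\Sym^j(Y_{N'})$, with successive quotients $\Lambda^j(N')$. Thus $\dim A=2^r$.

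We claim that $A^{(0)}=\one$. The half-braiding $\sigma_{Y_{N'},Y_N}$ is diagonal with respect to $Y_N=\one\oplus N$, by naturality. Comparing $\sigma_{Y_{N'},Y_N}\sigma_{Y_N,Y_{N'}}$ with the definition of $\omega$, we find that $\partial_{Y_{N'}}$ is, up to sign, the composite
$$
N\otimes Y_{N'}\to N\otimes N'\xrightarrow{\omega}\one\to Y_{N'}.
$$
By \eqref{eq:Leibniz}, $\partial_A$ lowers the filtration of $A$ by one. Up to sign, it induces the contraction $N\otimes\Lambda^j(N')\to\Lambda^{j-1}(N')$ defined by $\omega$. Since the pairing is nondegenerate, the adjoint map $\Lambda^j(N')\to N^*\otimes\Lambda^{j-1}(N')$ is injective for $j\geq1$. This proves the claim. For $X\in\C_K$ we have $\partial_{A\otimes X}=\partial_A\otimes\id$, and so
\begin{equation}\label{eq:free}
(A\otimes X)^{(0)}=X.
\end{equation}

Let $M$ be a left $A$-module in $\C_H$, and let $\mu:A\otimes M^{(0)}\to M$ be the action. By \eqref{eq:free}, $(\ker\mu)^{(0)}=\ker\mu\cap M^{(0)}=0$. Applying \eqref{eq:socle} to $\ker\mu$, we see that $\mu$ is injective. Applying it to $M$, we see that $\mu$ is bijective. Therefore $A\otimes-$ is an equivalence from $\C_K$ to the category ${}_A(\C_H)$ of $A$-modules, with inverse $M\mapsto M^{(0)}$.

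As $A$ is a commutative algebra in the center, ${}_A(\C_H)$ is monoidal under $\otimes_A$, and $A\otimes-:\C_H\to{}_A(\C_H)$ is an exact faithful monoidal functor. Hence
$$
\pi:\C_H\to\C_K,\qquad \pi(X)=(A\otimes X)^{(0)}
$$
is a tensor functor that restricts to the identity on $\C_K$. Its right adjoint is $A\otimes-$, so \cite[Lemma 6.2.4]{EGNO15} gives
\begin{equation}\label{eq:index}
\dim H=\dim A\cdot\dim K=2^r\dim K.
\end{equation}
By Lemma \ref{lem:parity}(1), $N$ centralizes $A$. The maps $\sigma_{N,M}$, for $A$-modules $M$, therefore define a half-braiding on $A\otimes N$ in ${}_A(\C_H)$. It follows that $\pi$ carries $\sigma_{N,X}$ to $\sigma_{N,\pi(X)}$.

Regard $N$ as an object of $\Z_K$ by restricting its half-braiding. It remains fermionic, and so does $W=N^*$. By the previous paragraph and \eqref{eq:Leibniz}, the assignment
$$
\Psi(X)=(\pi(X),\pi(\partial_X))
$$
is a tensor functor from $\C_H$ to the category of $\Lambda(N)$-modules in $\C_K$. The latter is the category of $\Lambda(W)$-comodules in $\C_K$, that is, $\C_{\Lambda(W)\#K}$.

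Since $\pi$ is exact, the largest subobject of $\Psi(X)$ annihilated by $N$ is $\pi(X^{(0)})=X^{(0)}$. Hence
$$
\Hom(\one,\Psi(X))=\Hom(\one,X^{(0)})=\Hom(\one,X).
$$
By rigidity, $\Psi$ is fully faithful. Its source and target have the same Frobenius-Perron dimension by \eqref{eq:index}. So $\Psi$ is an equivalence \cite[Proposition 6.3.3]{EGNO15}.
\end{proof}

\subsection{The main theorem}
With the constants \eqref{eq:ci}, we define
$$
b(L)=4^{\,e_1(L)+e_2(L)}\cdot\dim L\cdot\max_{U_0\in\mathcal{U}(L)}\bigl(2^{\dim U_0}\dim\B(U_0)\bigr).
$$
By \eqref{eq:center}, this number depends only on the braided tensor category $\Z_L$.

\begin{theorem}\label{thm:main}
Let $H$ be a finite-dimensional coquasi-Hopf algebra over an algebraically closed field of characteristic zero, with Majid coradical $L$. Then there are a coquasi-Hopf subalgebra $K$ with
$$
L\subseteq K\subseteq H,\qquad \dim K\leq b(L),
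$$
and a fermionic object $W\in{}^K_K\YD$, such that $H$ is gauge equivalent to $\Lambda(W)\#K$. If $H$ is a Hopf algebra, then $K$ is a Hopf subalgebra and $H$ is a cocycle deformation of $\Lambda(W)\#K$.
\end{theorem}
\begin{proof}
Take $U_0$, $w$ and $\E$ from Corollary \ref{coro:manyfermions}, and $N,N'$ from Lemma \ref{lem:Witt}. Writing $e_i=e_i(L)$, we have
$$
\dim N\geq(2w-e_2)-(w+\dim U_0)-e_1-(e_1+e_2)=w-\dim U_0-2e_1-2e_2.
$$
Proposition \ref{prop:splitting} provides $K$ and $W$, and
$$
\dim K=2^{-\dim N}\dim H=2^{w-\dim N}\dim\B(U_0)\dim L\leq b(L).
$$
The last assertion follows from \cite{Sch96}.
\end{proof}

Conversely, if $K$ has Majid coradical $L$ and $W\in\Z_K$ is fermionic, then $\Lambda(W)\#K$ has Majid coradical $L$. The object $W$ is semisimple, so it is specified by finitely many multiplicities. Up to gauge equivalence, the second and third steps of the generalized lifting method over $L$ thus reduce to dimension at most $b(L)$.

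\begin{corollary}\label{coro:generation}
Let $H$ be a coquasi-Hopf algebra with Majid coradical $L$. Then
\begin{itemize}
\item[(1)] $\dim H=2^rn$ for some integers $r\geq0$ and $n\leq b(L)$;
\item[(2)] $H$ is generated by the term $H_1$ of its coradical filtration together with a coquasi-Hopf subalgebra of dimension at most $b(L)$.
\end{itemize}
\end{corollary}
\begin{proof}
Assertion (1) is immediate. The tensor category $\C_{\Lambda(W)\#K}$ is generated by $\C_K$ and the subcomodule $\one\oplus W$ of $\Lambda(W)$. Since $W$ is fermionic, it is a semisimple $K$-comodule, so this subcomodule has Loewy length at most two. Transporting it along the equivalence of Proposition \ref{prop:splitting}, we obtain (2).
\end{proof}

\begin{corollary}\label{coro:odd}
If $\dim L$ is odd, then every finite-dimensional coquasi-Hopf algebra $H$ with Majid coradical $L$ satisfies
$$
\dim H\leq\dim L\cdot\max_{U_0\in\mathcal{U}(L)}\dim\B(U_0).
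$$
\end{corollary}
\begin{proof}
A symmetric fusion subcategory $\operatorname{Rep}(G,z)$ of $\Z_L$ with a nonzero odd object has $|G|$ even. But $|G|$ divides $(\dim L)^2$, by the Lagrange theorem for finite tensor categories \cite{EO04}. So $\Z_L$ has no nonzero fermionic object. The assertion now follows from Lemma \ref{lem:chain} and Corollary \ref{coro:multiplicity}.
\end{proof}

We can also state the result in terms of tensor categories.
\begin{corollary}
Let $\mathscr{D}$ be a finite integral tensor category. There is a constant $b$ with the following property. Every finite tensor category $\C$ whose simple objects generate a subcategory equivalent to $\mathscr{D}$ is equivalent to the category of comodules over an exterior algebra in a tensor subcategory $\mathscr{K}\subseteq\C$ with $\operatorname{FPdim}\mathscr{K}\leq b$. If $\mathscr{D}$ is semisimple, then $b$ can be chosen to depend only on $\operatorname{FPdim}\mathscr{D}$.
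\end{corollary}
\begin{proof}
Such a category $\C$ is integral, so $\C\simeq\C_H$ for some $H$ by \cite[Proposition 2.6]{EO04}. Then $\mathscr{D}\simeq\C_{H_{[0]}}$, and Theorem \ref{thm:main} applies. The last assertion holds because there are only finitely many integral fusion categories of a given dimension \cite{ENO05}.
\end{proof}

The following examples show that the exterior algebra, the gauge transformation and the hypothesis on the characteristic are all needed.
\begin{example}\rm
\begin{itemize}
\item[(1)] The Hopf algebras $\Lambda(\k^n)\#\k\mathbb{Z}_2$ have the same Majid coradical and unbounded dimension.
\item[(2)] Let $H$ be generated by a group-like element $g$ and elements $x_1,\dots,x_n$ with $\Delta(x_i)=x_i\otimes1+g\otimes x_i$, subject to
$$
g^4=1,\qquad gx_i=-x_ig,\qquad x_ix_j+x_jx_i=\delta_{i,j}(1-g^2).
$$
A nonzero Hopf ideal of $H$ contains a nonzero skew-primitive element, and hence contains $1-g^2$. So it is not nilpotent. Therefore $H$ is not isomorphic, as a Hopf algebra, to any $\Lambda(W)\#K$ with $W\neq0$.
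\item[(3)] In characteristic $p>2$, the Hopf algebras $\k[x]/(x^{p^n})$ with $x$ primitive have trivial coradical and unbounded odd dimension.
\end{itemize}
\end{example}

\begin{remark}\rm
To evaluate $b(L)$, one has to know which members of an explicit finite list of Nichols algebras over $L$ are finite-dimensional, and we give no procedure for deciding this. When $L$ is not cosemisimple, we also do not prove that $b(L)$ is bounded in terms of $\dim L$ alone.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AA20}Andruskiewitsch, N., and Angiono, I. ``On Nichols algebras over basic Hopf algebras." \textit{Math. Z.} 296 (2020): 1429-1469.
\bibitem{AC13}Andruskiewitsch, N., and Cuadra, J. ``On the structure of (co-Frobenius) Hopf algebras." \textit{J. Noncommut. Geom.} 7, no. 1 (2013): 83-104.
\bibitem{AEG01}Andruskiewitsch, N., Etingof, P., and Gelaki, S. ``Triangular Hopf algebras with the Chevalley property." \textit{Michigan Math. J.} 49 (2001): 277-298.
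\bibitem{AHS10}Andruskiewitsch, N., Heckenberger, I., and Schneider, H.-J. ``The Nichols algebra of a semisimple Yetter-Drinfeld module." \textit{Amer. J. Math.} 132 (2010): 1493-1547.
\bibitem{AS02}Andruskiewitsch, N., and Schneider, H.-J. ``Pointed Hopf algebras." In \textit{New Directions in Hopf Algebras}, 1-68. Cambridge: Cambridge University Press, 2002.
\bibitem{AS10}Andruskiewitsch, N., and Schneider, H.-J. ``On the classification of finite-dimensional pointed Hopf algebras." \textit{Ann. of Math.} (2) 171, no. 1 (2010): 375-417.
\bibitem{Ang13}Angiono, I. ``On Nichols algebras of diagonal type." \textit{J. Reine Angew. Math.} 683 (2013): 189-251.
\bibitem{Ang26}Angiono, I. ``Pointed Hopf algebras revisited, with a view from tensor categories." In \textit{International Congress of Mathematicians 2026}, Vol. 3, 153-171. 2026.
\bibitem{AG19}Angiono, I., and Garc\'ia Iglesias, A. ``Liftings of Nichols algebras of diagonal type II: all liftings are cocycle deformations." \textit{Selecta Math. (N.S.)} 25 (2019): Paper No. 5.
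\bibitem{AP13}Ardizzoni, A., and Pavarin, A. ``Bosonization for dual quasi-bialgebras and preantipode." \textit{J. Algebra} 390 (2013): 126-159.
\bibitem{BLS15}Barvels, A., Lentner, S., and Schweigert, C. ``Partially dualized Hopf algebras have equivalent Yetter-Drinfel'd modules." \textit{J. Algebra} 430 (2015): 303-342.
\bibitem{Bes97}Bespalov, Yu. ``Crossed modules and quantum groups in braided categories." \textit{Appl. Categ. Struct.} 5 (1997): 155-204.
\bibitem{BCPV19}Bulacu, D., Caenepeel, S., Panaite, F., and Van Oystaeyen, F. \textit{Quasi-Hopf Algebras: A Categorical Approach}. Cambridge: Cambridge University Press, 2019.
\bibitem{BN02}Bulacu, D., and Nauwelaerts, E. ``Radford's biproduct for quasi-Hopf algebras and bosonization." \textit{J. Pure Appl. Algebra} 174, no. 1 (2002): 1-42.
\bibitem{Del02}Deligne, P. ``Cat\'egories tensorielles." \textit{Mosc. Math. J.} 2 (2002): 227-248.
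\bibitem{EGNO15}Etingof, P., Gelaki, S., Nikshych, D., and Ostrik, V. \textit{Tensor Categories}. Mathematical Surveys and Monographs 205. Providence, RI: American Mathematical Society, 2015.
\bibitem{ENO05}Etingof, P., Nikshych, D., and Ostrik, V. ``On fusion categories." \textit{Ann. of Math.} (2) 162 (2005): 581-642.
\bibitem{EO04}Etingof, P., and Ostrik, V. ``Finite tensor categories." \textit{Mosc. Math. J.} 4, no. 3 (2004): 627-654.
\bibitem{GS88}Goddard, P., and Schwimmer, A. ``Factoring out free fermions and superconformal algebras." \textit{Phys. Lett. B} 214 (1988): 209-214.
\bibitem{Gra00}Gra\~na, M. ``On Nichols algebras of low dimension." In \textit{New Trends in Hopf Algebra Theory}, 111-134. Contemporary Mathematics 267. Providence, RI: American Mathematical Society, 2000.
\bibitem{HN99}Hausser, F., and Nill, F. ``Doubles of quasi-quantum groups." \textit{Comm. Math. Phys.} 199 (1999): 547-589.
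\bibitem{HS10}Heckenberger, I., and Schneider, H.-J. ``Root systems and Weyl groupoids for Nichols algebras." \textit{Proc. Lond. Math. Soc.} 101 (2010): 623-654.
\bibitem{HLYY26}Huang, H.-L., Liu, G., Yang, Y., and Ye, Y. ``On the classification of finite quasi-quantum groups over abelian groups." \textit{Adv. Math.} 486 (2026): Paper No. 110740.
\bibitem{Li26}Li, B. ``Reflections of Nichols algebras in braided monoidal categories." arXiv:2611.08900.
\bibitem{Mei22}Meir, E. ``Geometric perspective on Nichols algebras." \textit{J. Algebra} 601 (2022): 390-422.
\bibitem{Mug03}M\"uger, M. ``On the structure of modular categories." \textit{Proc. Lond. Math. Soc.} 87 (2003): 291-308.
\bibitem{NS08}Ng, S.-H., and Schauenburg, P. ``Central invariants and higher indicators for semisimple quasi-Hopf algebras." \textit{Trans. Amer. Math. Soc.} 360 (2008): 1839-1860.
\bibitem{ASC26}``On the Andruskiewitsch--Schneider conjecture." arXiv:2612.22198.
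\bibitem{Sch96}Schauenburg, P. ``Hopf bi-Galois extensions." \textit{Comm. Algebra} 24 (1996): 3797-3825.
\bibitem{Shi19}Shimizu, K. ``Non-degeneracy conditions for braided finite tensor categories." \textit{Adv. Math.} 355 (2019): Paper No. 106778.
\bibitem{XH26}Xiong, R., and Hu, N. ``Finite-dimensional Hopf algebras generated by the coradical." arXiv:2611.24447.
\bibitem{YZ26}Yu, J., and Zhen, X. ``Quasi-quantum groups arising from cotensor coquasi-Hopf algebras." arXiv preprint, October 2026.
\end{thebibliography}
\end{document}
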